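\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{\mathbb S}
\newcommand{\tor}{\mathbb T}
\newcommand{\Sing}{\mathcal S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The sharp dimension in Schoen's conjecture for tori]{The sharp dimension of the singular set\\ in Schoen's conjecture for tori}
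\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $L^\infty$-metric on the $n$-torus is flat if it is smooth with nonnegative scalar curvature outside a closed set of Hausdorff dimension at most $n-3+\frac2n$. Nothing else is assumed about the set. The bound is optimal: under any larger bound, every closed $n$-manifold carries an $L^\infty$-metric with positive scalar curvature outside a Cantor set. The same number is the threshold for Llarull's theorem and for the positive mass theorem. The main step is the essential self-adjointness of the Dirac operator on the regular part.
\end{abstract}
\maketitle

\section{Introduction}

By the work of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL80}, the only smooth metrics of nonnegative scalar curvature on a torus are the flat ones. If the curvature condition is imposed only outside a closed set, then negative curvature may be hidden in that set. In this paper we determine how large the set must be for this to happen, among metrics that are bi-Lipschitz to a smooth one.

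Let $n\ge3$. An \emph{$L^\infty$-metric} on a Riemannian manifold $(M^n,g_0)$ is a measurable metric $g$ such that, for some constant $\Lambda$,
\begin{equation}\label{eq:Lambda}
\Lambda^{-1}g_0\le g\le\Lambda g_0\quad\text{almost everywhere.}
\end{equation}
Our metrics will be smooth outside a closed set $\Sing$, and the scalar curvature $R(g)$ is only considered there. The following conjecture is recorded in \cite[Conjecture 1.5]{LiM}.

\begin{conjecture}[Schoen]\label{conj}
Let $g$ be an $L^\infty$-metric on a closed manifold of nonpositive Yamabe invariant. If $g$ is smooth with $R(g)\ge0$ outside a closed submanifold of codimension at least three, then $g$ extends to a smooth Ricci-flat metric, possibly after a change of smooth structure along the submanifold.
\end{conjecture}

Wang--Wang--Xie \cite{WWX} proved the conjecture for tori. We extend their theorem to arbitrary closed sets, in the full range of dimensions in which it is true. Put
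\[
d_n:=n-3+\frac2n=\frac{(n-1)(n-2)}{n}.
\]

\begin{theorem}\label{A}
Let $M=\tor^n$, or more generally let $M^n$ be a closed connected spin manifold with a map of nonzero degree to $\tor^n$. Let $g$ be an $L^\infty$-metric on $M$ that is smooth with $R(g)\ge0$ outside a closed set $\Sing$, and assume that
\[
\dim_{\Haus}\Sing\le d_n .
\]
Then there is a bi-Lipschitz homeomorphism from $M$ to a flat torus which is a smooth Riemannian isometry on $M\setminus\Sing$. It identifies the metric completion of $(M\setminus\Sing,g)$ with that torus.
\end{theorem}

\begin{theorem}\label{B}
Let $d>d_n$.
\begin{enumerate}
\item Every closed $n$-manifold has an $L^\infty$-metric that is smooth with $R\ge1$ outside a Cantor set of Hausdorff and Minkowski dimension less than $d$.
\item There is an asymptotically flat $L^\infty$-metric on $\R^n$ of negative ADM mass that is smooth with $R>0$ outside such a Cantor set.
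\end{enumerate}
\end{theorem}

Thus rigidity of the torus holds for all closed singular sets of dimension at most $d$ if and only if $d\le d_n$. In particular, codimension greater than two is not enough.

Conjecture \ref{conj} was proved for $n=3$ by Li--Mantoulidis \cite{LiM}, and Kazaras \cite{Kaz} obtained results for $n=4$. It fails for certain manifolds of high dimension, by Cecchini--Frenck--Zeidler \cite{CFZ}. For tori, Wang--Xie \cite{WX} and Dai--Wang--Wang--Wei \cite{DWWW} treated codimension at least about $n/2+1$. The strongest earlier results rest on conformal blow-up of $\Sing$, as developed in \cite{WX,BHHSZ}.
\begin{itemize}
\item Besides simplicial sets of codimension three, Wang--Wang--Xie consider closed sets having a neighborhood $U$ for which $\pi_1(U)\to\pi_1(\tor^n)$ is not onto \cite[Theorem 5.1]{WWX}. They obtain Ricci-flatness off $\Sing$ below Hausdorff dimension $d_n$. (Equality is allowed in their statement, but the proof uses an exponent strictly between $\dim_{\Haus}\Sing$ and $d_n$.) For flatness they require Minkowski dimension at most $n-3+\frac1{n-1}$.
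\item Bi--Zhu \cite[Theorem D]{BZ} need no such neighborhood and no spin structure, and they allow a class of enlargeable metric spaces. They exclude positive scalar curvature when the Assouad dimension of $\Sing$ is less than $d_n$, and prove flatness when it is less than $n-3+\frac1{n-1}$.
\item Khuri--Wang--Wang \cite{KWW} prove that the mass of an asymptotically flat $L^\infty$-metric with $R\ge0$ is nonnegative when $\dim_{\Haus}\Sing<d_n$. They leave open where in $[d_n,n-2]$ the true threshold lies.
\end{itemize}
The smaller number $n-3+\frac1{n-1}$ also appears, with an improvement depending on $\Lambda$, in the work of Antonelli--Sz\'ekelyhidi \cite{AS} on Ricci lower bounds. Theorem \ref{B} answers the question of \cite{KWW}. That $d_n$ is the natural threshold was suggested in \cite{BZ} on the basis of a warped toric band, whose ends are not $L^\infty$ singularities.

We do not blow up the singular set. Theorem \ref{A} is deduced from the following result on the incomplete manifold $M\setminus\Sing$.

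\begin{theorem}\label{C}
Let $(M^n,g_0)$ be a closed connected spin manifold and let $\Lambda\ge1$. There is $\varepsilon=\varepsilon(M,g_0,\Lambda)>0$ with the following property. Suppose that $g$ satisfies \eqref{eq:Lambda} and is smooth, with scalar curvature bounded below, outside a closed set $\Sing$ with $\dim_{\Haus}\Sing<d_n+\varepsilon$. Then the Dirac operator of $g$ is essentially self-adjoint on $C_c^\infty(M\setminus\Sing)$, and the domain of its closure is $\{\varphi\in L^2:\nabla\varphi\in L^2\}$.
\end{theorem}

To prove it, we solve the Dirac equation with an absorbing potential $iV$ that forces the solution $\varphi$ to vanish near $\Sing$. Absorption controls $\int V|\varphi|^2$. To remove $V$ by the Lichnerowicz formula and the refined Kato inequality, we need $\int V^2|\varphi|^p$ to be small for some $p>\frac{n-2}{n-1}$. H\"older's inequality connects these two integrals when $\dim_{\Haus}\Sing<d_n$. To reach and pass $d_n$, we write the current of $\varphi$ as a sum of wedge products of forms that are almost closed wherever the Kato inequality is almost an equality. The flux of such a current is small, and this gives the missing gain.

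Theorem \ref{C} also gives the optimal version of the $L^\infty$ Llarull theorem, which was proved in \cite[Theorem 1.3]{WWX} for simplicial sets of codimension at least three.

\begin{theorem}\label{D}
Let $g$ be an $L^\infty$-metric on a closed connected spin manifold $M^n$, smooth with $R(g)\ge n(n-1)$ outside a closed set $\Sing$ with $\dim_{\Haus}\Sing\le d_n$. Let $\Phi\colon M\to\sph^n$ be a Lipschitz map of nonzero degree that is smooth and area-non-increasing outside $\Sing$. Then $\Phi$ is an isometry from the metric completion of $(M\setminus\Sing,g)$ to the unit sphere.
\end{theorem}

The proofs show that Theorems \ref{A} and \ref{D} remain true for $\dim_{\Haus}\Sing<d_n+\varepsilon(M,g_0,\Lambda)$. They use the spin structure in an essential way.

Section \ref{sec:spinor} contains two estimates for spinors, from which Theorem \ref{C} is derived in Section \ref{sec:esa}. Section \ref{sec:index} applies index theory on the regular part, and Section \ref{sec:rigidity} completes the proofs of Theorems \ref{A} and \ref{D}. Section \ref{sec:examples}, which can be read independently, proves Theorem \ref{B}. Two potential estimates needed there are proved in the appendix.

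\section{Spinor estimates for $L^\infty$-metrics}\label{sec:spinor}

In Sections \ref{sec:spinor}--\ref{sec:rigidity}, $M$ is a closed connected spin manifold, $g$ satisfies \eqref{eq:Lambda} and is smooth on $X:=M\setminus\Sing$, and
\[
\Haus^{n-2}(\Sing)=0,\qquad R(g)\ge-R_0\ \text{ on }X
\]
for some $R_0\ge0$. Balls and distances refer to $g_0$, while norms and integrals refer to $g$. The letter $C_0$ denotes constants that depend only on $(M,g_0,\Lambda)$.

We use two standard facts about a compact $\Haus^{n-2}$-null set $Z$ in a closed connected Riemannian $n$-manifold. First, $Z$ has zero capacity: there are smooth functions $0\le\eta_j\le1$ vanishing near $Z$, with $\eta_j\to1$ a.e.\ and $\|\nabla\eta_j\|_2\to0$. Second, curves and discs can be perturbed off $Z$. Hence removing $Z$ preserves connectedness, the length metric and the fundamental group.

Let $D$ be the Dirac operator on the complex spinor bundle $\Sigma$ of $(X,g)$. Clifford multiplication $c(w)$ is skew-Hermitian with $c(w)^2=-|w|^2$; see \cite{LM}. Let $H^1$ be the space of spinors on $X$ with $\varphi,\nabla\varphi\in L^2$, and let $H^1_c$ consist of those with compact support in $X$.

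\begin{lemma}\label{lem:H1}
The space $C_c^\infty(X;\Sigma)$ is dense in $H^1$, the inclusion $H^1\subset L^2$ is compact, and $H^1$ is the domain of the closure of $D$.
\end{lemma}

\begin{proof}
Approximate $\varphi$ by $\eta_j\min\{1,T/|\varphi|\}\varphi$, letting $j\to\infty$ and then $T\to\infty$. This gives density. The Sobolev inequality on $M$, applied to $|\varphi|$, now gives $H^1\subset L^{2n/(n-2)}$. Compactness follows from this and Rellich's theorem on compact subsets of $X$. Finally, on $C_c^\infty$ we have $|D\varphi|\le\sqrt n|\nabla\varphi|$ and, by the Lichnerowicz formula, $\|\nabla\varphi\|_2^2\le\|D\varphi\|_2^2+\frac{R_0}4\|\varphi\|_2^2$.
\end{proof}

For $\varphi\in H^1_c$, define its length, maximal function and current by
\[
a=|\varphi|,\qquad A(x)=\sup_{B\ni x}\Big(\frac1{\vol B}\int_Ba^2\Big)^{1/2},\qquad \langle J,w\rangle=\langle ic(w)\varphi,\varphi\rangle,
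\]
where $B$ ranges over open balls of $M$. The vector field $J$ is real, and
\begin{equation}\label{eq:divJ}
|J|\le a^2,\qquad \dv J=2\re\langle iD\varphi,\varphi\rangle .
\end{equation}
Where $a>0$, put $\xi=\nabla a/a$ and
\begin{equation}\label{eq:Xi}
\Xi_w=\nabla_w\varphi-\frac1{n-1}\big(n\langle\xi,w\rangle+c(w)c(\xi)\big)\varphi .
\end{equation}
The spinor-valued one-form $\Xi$ is the defect in the refined Kato inequality; compare \cite{Hij,CGH}. Our first estimate is an integrated form of that inequality.

\begin{proposition}\label{prop:Kato}
Let $0<\gamma<\frac1{n-1}$, $p=\frac{n-2}{n-1}+\gamma$ and $T\ge1$. For $\varphi\in H^1_c$, set $\omega=\max\{a,T\}^{p-2}$ and
\[
K=\int_{\{a\le T\}}\omega|\nabla\varphi|^2+\int_{\{a>T\}}\omega\Big(|\Xi|^2+\frac\gamma2|\nabla a|^2\Big).
\]
Then
\[
K\le\frac5\gamma\int\omega|D\varphi|^2+\frac{R_0}4\int\omega a^2 .
\]
\end{proposition}

The second estimate is the main result of this section. It bounds the flux of $J$ by the defect. Fix a smooth function $\chi_0\colon\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

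\begin{proposition}\label{prop:flux}
There is a finite set $\mathcal Q\subset[\frac12,\frac32]$, depending only on $n$, with the following property. Let $\varphi\in H^1_c$, $T\ge1$, $\chi=\chi_0(a/T)$, and
\[
\Gamma=\one_{\{a>T\}}|\Xi|+\one_{\{T<a<2T\}}|\nabla a| .
\]
Then, for every $t>0$ with $\{A>t\}\ne M$,
\[
\Big|\int_{\{A>t\}}\dv(\chi^2J)\Big|\le C_0\sum_{q\in\mathcal Q}t^{2-q}\int_{\{A>t\}}a^{q-1}\Gamma .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:Kato}}
The term subtracted from $\nabla\varphi$ in \eqref{eq:Xi} has squared norm $\frac n{n-1}|\nabla a|^2$. Its real inner product with $\nabla\varphi$ is $\frac1{n-1}\big(n|\nabla a|^2-\re\langle D\varphi,c(\xi)\varphi\rangle\big)$. Therefore
\[
|\nabla\varphi|^2=|\Xi|^2+\frac n{n-1}|\nabla a|^2-\frac2{n-1}\re\langle D\varphi,c(\xi)\varphi\rangle .
\]
Pairing $\varphi$ with $\omega\varphi\in H^1_c$ in the Lichnerowicz formula gives
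\begin{multline*}
\int\omega|\nabla\varphi|^2-(2-p)\int_{\{a>T\}}\omega|\nabla a|^2\\
\le\int\omega|D\varphi|^2+(2-p)\int_{\{a>T\}}\omega|D\varphi||\nabla a|+\frac{R_0}4\int\omega a^2 .
\end{multline*}
Insert the preceding identity on $\{a>T\}$, and note that $\frac n{n-1}-(2-p)=\gamma$. The mixed terms are at most $3|D\varphi||\nabla a|\le\frac\gamma2|\nabla a|^2+\frac9{2\gamma}|D\varphi|^2$. The proposition follows. \qed

\subsection{Factorization of the current}

\begin{lemma}\label{lem:factor}
In the setting of Proposition \ref{prop:flux}, the form $\chi^2\iota_J\vol_g$ is a sum of at most two products $\alpha\wedge\beta$ of complex forms of class $W^{1,1}$ on $M$. For each product there is $q\in[\frac12,\frac32]$, depending only on $n$, such that
\[
|\alpha|\le C_0a^q,\quad|d\alpha|\le C_0a^{q-1}\Gamma,\qquad|\beta|\le C_0a^{2-q},\quad|d\beta|\le C_0a^{1-q}\Gamma .
\]
\end{lemma}

\begin{proof}
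\emph{Step 1: A nonvanishing form of middle degree.}
Let $l=\lfloor n/2\rfloor$. The spinor module $\Sigma_n$ has a nondegenerate complex bilinear form $\mathfrak b$ with $\mathfrak b(c(w)\psi,\psi')=\pm\mathfrak b(\psi,c(w)\psi')$, for a fixed sign. This form is $\mathrm{Spin}(n)$-invariant. Define an $l$-form $\Omega(\psi)$ by
\[
\Omega(\psi)(e_{i_1},\dots,e_{i_l})=\mathfrak b\big(c(e_{i_1})\cdots c(e_{i_l})\psi,\psi\big),\qquad i_1<\dots<i_l .
\]
It is classical that $\Omega(\psi)\ne0$ for $\psi\ne0$; we recall the reason.

Put $z_j=e_{2j-1}+ie_{2j}$. The operator $Z=c(z_1)\cdots c(z_l)$ has rank one, say $Z\psi=\lambda(\psi)\psi_0$. Since $\mathfrak b(Z\psi,\psi')=\pm\mathfrak b(\psi,Z\psi')$, the functional $\mathfrak b(\psi_0,\cdot)$ is a nonzero multiple of $\lambda$. So $\Omega(\psi)(z_1,\dots,z_l)$ is a fixed nonzero multiple of $\lambda(\psi)^2$. The components of $\Omega(c(e_j)\psi)$ agree with those of $\Omega(\psi)$ up to signs. Hence, if $\Omega(\psi)=0$, then $\lambda$ vanishes on all the spinors $c(e_{j_1})\cdots c(e_{j_k})\psi$. These span $\Sigma_n$ unless $\psi=0$.

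\smallskip
\emph{Step 2: The products.}
For a unit spinor $\psi$, contract the identity $\Omega\wedge*\overline\Omega=|\Omega|^2\vol$ with its current $J$. This gives
\begin{equation}\label{eq:wedge}
\iota_J\vol=\frac{\iota_J\Omega}{|\Omega|^2}\wedge*\overline\Omega+\frac{(-1)^l\,\Omega}{|\Omega|^2}\wedge\iota_J{*\overline\Omega}.
\end{equation}
If $n\ge4$, all four factors have degree at least $l-1\ge\frac{n-1}4$. If $n=3$, then $\psi$ is an eigenvector of $c(J)$ and $\mathfrak b$ is skew. In that case $\iota_J\Omega=0$, and only a product of two one-forms remains.

Thus \eqref{eq:wedge} is a sum of terms $F(\psi)\wedge G(\psi)$, where $F$ and $G$ are smooth equivariant maps on the unit sphere of $\Sigma_n$, with values in forms of degrees $k$ and $n-1-k$, and where $q:=\frac{2k}{n-1}\in[\frac12,\frac32]$. Set
\[
\alpha=\chi\,a^qF(\varphi/a),\qquad\beta=\chi\,a^{2-q}G(\varphi/a).
\]
These forms have compact support in $X$ and are of class $W^{1,1}$ by the chain rule. Their products add up to $\chi^2\iota_J\vol_g$.

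\smallskip
\emph{Step 3: The differentials.}
The required bounds are pointwise statements about the $1$-jet of $\varphi$, so we may take $\varphi$ smooth and nonzero. Consider $\hat g=e^{2u}g$ with $e^u=a^{2/(n-1)}$. Under the usual isometric identification of spinor bundles, its spin connection is
\[
\hat\nabla_w=\nabla_w-\tfrac12c(w)c(\nabla u)-\tfrac12w(u).
\]
Hence $\hat\nabla(\varphi/a)=\Xi/a$. The form $a^qF(\varphi/a)=e^{ku}F(\varphi/a)$ is the one that $F$ assigns to the unit spinor $\varphi/a$ in the metric $\hat g$. By equivariance, its $\hat g$-covariant derivative is obtained by applying the differential of $F$ to $\hat\nabla(\varphi/a)$. In terms of $g$ this gives $|d(a^qF(\varphi/a))|\le C_0a^{q-1}|\Xi|$. Also $|\nabla\chi|\le C_0\one_{\{T<a<2T\}}|\nabla a|/a$. This proves the bound for $d\alpha$, and $d\beta$ is treated in the same way.
\end{proof}

\subsection{Truncation of forms and proof of Proposition \ref{prop:flux}}
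The next lemma is a relative of the Lipschitz truncation of Acerbi--Fusco \cite{AF} and of Schiffer's truncation of closed forms \cite{Sch}. Here it matters that $M$ is a manifold across $\Sing$.

\begin{lemma}\label{lem:trunc}
Let $O\subsetneq M$ be open and let $\varrho=\dist(\cdot,M\setminus O)$. There is a linear operator $\alpha\mapsto\alpha^O$ on integrable forms such that:
\begin{enumerate}
\item $d(\alpha^O)=(d\alpha)^O$ for $\alpha\in W^{1,1}$;
\item $\alpha^O=\alpha$ a.e.\ on $M\setminus O$;
\item $\int_O|\alpha^O|\le C_0\int_O|\alpha|$;
\item $|\alpha^O(x)|\le C_0\,\varrho(x)^{-n}\int_{B(x,\varrho(x))}|\alpha|$ for a.e.\ $x\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Lambda} we may use $g_0$ for all norms. Embed $M$ in a Euclidean space, and let $\pi$ be the nearest point retraction of a tubular neighborhood. For $z$ in the Euclidean unit ball, put
\[
\Phi_z(x)=\pi\big(x+c_0\varrho(x)z\big).
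\]
Choose $c_0>0$ small, depending only on $(M,g_0)$. Then $\Phi_z-\mathrm{id}$ is $\frac12$-Lipschitz for the Euclidean distance, and $\Phi_z(x)\in B(x,\varrho(x))$ for $x\in O$. So the maps $\Phi_z$ are uniformly bi-Lipschitz, fix $M\setminus O$, and send $O$ into $O$. Let $\alpha^O$ be the average of $\Phi_z^*\alpha$ over $z$.

Bi-Lipschitz pullback commutes with $d$, which gives (1). We have $d\varrho=0$ a.e.\ outside $O$, which gives (2). A change of variables gives (3). Finally, since $\pi$ is a submersion, the image of Lebesgue measure under $z\mapsto\Phi_z(x)$ has density at most $C_0\varrho(x)^{-n}$. This gives (4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Apply Lemma \ref{lem:trunc} to the open set $O=\{A>t\}$ and the forms of Lemma \ref{lem:factor}. For $x\in O$, the ball $B(x,2\varrho(x))$ meets $M\setminus O$, so the mean of $a^2$ over it is at most $t^2$. Also $a\le t$ a.e.\ outside $O$. Hence
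\[
|\alpha^O|\le C_0t^q,\qquad|\beta^O|\le C_0t^{2-q}\qquad\text{a.e.\ on }M.
\]
These forms are bounded and have integrable differentials. By mollification, the Leibniz rule holds for their product and $\int_Md(\alpha^O\wedge\beta^O)=0$. We also have $\int_M\dv(\chi^2J)=0$. By (1) and (2), the forms $\dv(\chi^2J)\vol_g$ and $\sum d(\alpha^O\wedge\beta^O)$ agree a.e.\ outside $O$. Their integrals over $O$ therefore agree, and (3) gives
\[
\Big|\int_O\dv(\chi^2J)\Big|\le C_0\sum\Big(t^{2-q}\int_O|d\alpha|+t^q\int_O|d\beta|\Big).
\]
Now use Lemma \ref{lem:factor}, and let $\mathcal Q$ consist of the numbers $q$ and $2-q$.
\end{proof}

\section{Essential self-adjointness of the Dirac operator}\label{sec:esa}

In this section we prove Theorem \ref{C}. For $0<\gamma\le\frac1{10n}$, set
\begin{equation}\label{eq:param}
p=\frac{n-2}{n-1}+\gamma,\qquad\kappa=5\gamma,\qquad b=2-p+\kappa,\qquad m=2b+p,\qquad s=2+\frac pb .
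\end{equation}
Then $\frac12<p<1<b<2$ and $3<m<4$, and
\begin{equation}\label{eq:rel}
m=b+2+\kappa=4-p+2\kappa,\qquad\frac2s+\frac pm=1 .
\end{equation}
Moreover $(n-2)b-np=(3n-8)\gamma>0$, so that
\begin{equation}\label{eq:gain}
d_n<n-s<n-2 .
\end{equation}

\begin{proposition}\label{prop:approx}
Suppose that $\Haus^{n-s}(\Sing)=0$, and let $f\in C_c^\infty(X;\Sigma)$. For every $\delta\in(0,1]$ there are $\varphi\in H^1_c$ and a measurable function $V\ge\delta a^b$ such that $V\varphi\in L^2$ and
\begin{equation}\label{eq:abs}
D\varphi+i(1+V)\varphi=f .
\end{equation}
The number $N:=1+\int a^m$ is finite, and
\begin{equation}\label{eq:source}
\int V^2a^p\le C_0\delta^2N .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:small}
If $\gamma$ is sufficiently small, depending only on $(M,g_0,\Lambda)$, then these solutions satisfy $\delta^2N\to0$ as $\delta\to0$.
\end{proposition}

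By \eqref{eq:divJ}, a solution of \eqref{eq:abs} satisfies
\begin{equation}\label{eq:balance}
\dv J=2(1+V)a^2+2\re\langle if,\varphi\rangle,\qquad\text{and hence}\qquad\int(1+V)a^2\le\|f\|_2^2 .
\end{equation}
We stress that the constants $C_0$ do not depend on $\gamma$. For instance, since $3<m<4$, the maximal theorem gives
\begin{equation}\label{eq:HL}
\int A^m\le C_0N .
\end{equation}

\subsection{Proof of Proposition \ref{prop:approx}}\

\emph{Step 1: A regularized equation.}
By compactness and the Vitali covering lemma, we can cover $\Sing$ by finitely many small open balls $B_j=B(x_j,r_j)$ such that the balls $\frac13B_j$ are disjoint, $f=0$ on each $3B_j$, and
\[
\sum_jr_j^{n-s}\le\delta^s .
\]
Interpolating between $g$ and $g_0$, choose a smooth metric $g'$ on $M$ that satisfies \eqref{eq:Lambda} and equals $g$ near $M\setminus\bigcup B_j$. In Steps 1 and 2 we work with $g'$ and its Dirac operator $D'$.

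Let $\varrho_j=(\dist(\cdot,x_j)-r_j)_+$. For $0<\tau<\min r_j$, put
\[
Y_\tau=\max_j\frac{4\sqrt\Lambda}{\varrho_j+\tau}\one_{2B_j},\qquad W(\psi)=\delta\min\{|\psi|,1/\tau\}^b .
\]
Since $D'$ is self-adjoint and the potentials are bounded and nonnegative, the map
\[
\psi\mapsto\big(D'+i(1+Y_\tau+W(\psi))\big)^{-1}f
\]
is well defined and continuous on $L^2$. Its image is bounded in $W^{1,2}(M)$. By Schauder's theorem it has a fixed point $\varphi_\tau$. Write $a_\tau=|\varphi_\tau|$ and $W=W(\varphi_\tau)$. Then \eqref{eq:balance} holds with $V=Y_\tau+W$.

\smallskip
\emph{Step 2: Bounds independent of $\tau$.}
Test \eqref{eq:balance} with $H=\zeta_j(\varrho_j+\tau)^{-7}$, where the cutoff $\zeta_j$ equals $1$ on $2B_j$, vanishes outside $3B_j$, and has gradient at most $C_0/r_j$. We get $\int(2HY_\tau-|\nabla H|)a_\tau^2\le0$. The expression in parentheses is at least $\sqrt\Lambda(\varrho_j+\tau)^{-8}$ on $2B_j$, and at least $-C_0r_j^{-8}$ on $3B_j\setminus2B_j$. Therefore
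\begin{equation}\label{eq:agmon}
\int_{2B_j}\Big(\frac{r_j}{\varrho_j+\tau}\Big)^8a_\tau^2\le C_0\int_{3B_j}a_\tau^2 .
\end{equation}
In particular, $Y_\tau\varphi_\tau$ is bounded in $L^2$ as $\tau\to0$.

Next test \eqref{eq:balance} with $W$. Since $a_\tau|\nabla W|\le bW|\nabla\varphi_\tau|$, we obtain
\[
\|W\varphi_\tau\|_2\le\tfrac b2\|\nabla\varphi_\tau\|_2+\|f\|_2 .
\]
The equation and the Lichnerowicz formula for $g'$ give $\|\nabla\varphi_\tau\|_2\le\|W\varphi_\tau\|_2+C'$, with $C'$ independent of $\tau$. As $b<2$, both $\nabla\varphi_\tau$ and $W\varphi_\tau$ are bounded in $L^2$.

\smallskip
\emph{Step 3: The limit.}
Along a sequence $\tau\to0$, the spinors $\varphi_\tau$ converge to some $\varphi$ weakly in $W^{1,2}$, strongly in $L^2$, and almost everywhere. By \eqref{eq:agmon}, $\varphi=0$ on every $B_j$. So we may regard $\varphi$ as an element of $H^1_c$ for the metric $g$.

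Let $Y=\lim Y_\tau$ outside $\bigcup\overline B_j$, let $Y=0$ on $\bigcup\overline B_j$, and set $V=Y+\delta a^b$. Then $V\varphi\in L^2$ by Fatou's lemma. Equation \eqref{eq:abs} holds outside the balls by passage to the limit, and both of its sides vanish on the balls. Since $a\in L^{2b+2}$ and $m<2b+2$, the number $N$ is finite.

On $2B_j\setminus B_j$ we have $r_j/\varrho_j\ge1$. As $4p\ge2$, Jensen's inequality and \eqref{eq:agmon} give
\[
\int_{2B_j\setminus B_j}\varrho_j^{-2}a^p\le r_j^{-2}\int_{2B_j\setminus B_j}\big((r_j/\varrho_j)^8a^2\big)^{p/2}\le C_0r_j^{n-2}\inf_{\frac13B_j}A^p .
\]
By H\"older's inequality, \eqref{eq:rel} and \eqref{eq:HL},
\[
\int Y^2a^p\le C_0\Big(\sum_jr_j^{n-s}\Big)^{2/s}\Big(\sum_jr_j^n\inf_{\frac13B_j}A^m\Big)^{p/m}\le C_0\delta^2N .
\]
Since also $\int(\delta a^b)^2a^p\le\delta^2N$, we obtain \eqref{eq:source}. \qed

\subsection{Proof of Proposition \ref{prop:small}}
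We integrate Proposition \ref{prop:flux} against a small power of $t$. This way of gaining an exponent is modeled on Lewis's treatment of very weak solutions \cite{Lew}.

Fix $T\ge1$. Below, $C$ may depend on $(M,g_0,\Lambda)$, $\gamma$, $f$ and $R_0$, and $C_T$ may also depend on $T$. No constant depends on $\delta$. Put $y=\delta N^{1/2}$. We have $|D\varphi|\le|f|+a+Va$, $\omega\le T^{p-2}$ and $\omega a^2\le a^p$. So Proposition \ref{prop:Kato}, \eqref{eq:source} and \eqref{eq:balance} give
\begin{equation}\label{eq:K}
K^{1/2}\le C_0\gamma^{-1/2}y+CT^{p/2-1}.
\end{equation}

By the weak type maximal inequality and \eqref{eq:balance}, there is $t_0>0$, independent of $\delta$, with $\{A>t_0\}\ne M$. Let
\[
h=(A^\kappa-t_0^\kappa)_+=\int_{t_0}^\infty\kappa t^{\kappa-1}\one_{\{A>t\}}\,dt .
\]
The function $h\dv(\chi^2J)$ is integrable, because $ha\le A^{1+\kappa}\in L^2$ and $\nabla\varphi\in L^2$. Proposition \ref{prop:flux} and Fubini's theorem yield
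\[
\Big|\int h\dv(\chi^2J)\Big|\le C_0\kappa\sum_{q\in\mathcal Q}\int a^{q-1}A^{2-q+\kappa}\,\Gamma .
\]
The factor $\kappa$ survives the integration in $t$ because $2-q\ge\frac12$.

We estimate the two parts of $\Gamma$ separately. Since $q\ge\frac12>\frac p2$ and $a\le A$, we have
\[
a^{q-1}A^{2-q+\kappa}\le a^{p/2-1}A^{2-p/2+\kappa}=\omega^{1/2}A^{m/2}\qquad\text{on }\{a>T\}.
\]
On $\{T<a<2T\}$ the same quantity is at most $C_TA^{3/2+\kappa}$. Set $\vartheta=(3+2\kappa)/m$, which is less than $1$ because $p<1$. The Cauchy--Schwarz inequality and \eqref{eq:HL} give
\begin{equation}\label{eq:upper}
\Big|\int h\dv(\chi^2J)\Big|\le C_0\kappa K^{1/2}N^{1/2}+C_TK^{1/2}N^{\vartheta/2}.
\end{equation}

On the other hand, by \eqref{eq:balance},
\[
h\dv(\chi^2J)\ge2\delta h\chi^2a^{b+2}-2|f|A^{1+\kappa}-C_TA^\kappa\one_{\{T<a<2T\}}|\nabla a| .
\]
Here $h\chi^2\ge a^\kappa-C_T$, while $\delta\int a^{b+2}\le\|f\|_2^2$ and $b+2+\kappa=m$. Integrating and using \eqref{eq:upper}, we find
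\begin{equation}\label{eq:N}
\delta N\le C_0\kappa K^{1/2}N^{1/2}+C_T(1+K^{1/2})N^{\vartheta/2}.
\end{equation}

Divide by $N^{1/2}$ and insert \eqref{eq:K}. The first term on the right contributes $y$ with a coefficient at most $C_0\kappa\gamma^{-1/2}=5C_0\gamma^{1/2}$. We fix $\gamma$ so small that this is at most $\frac12$. Then
\[
y\le CT^{p/2-1}+C_T(1+y)N^{(\vartheta-1)/2}.
\]
Suppose that $y\ge y_0>0$ along a sequence $\delta\to0$. Then $N=y^2/\delta^2\to\infty$. Dividing by $y$ and passing to the limit gives $y_0\le CT^{p/2-1}$, which is false for large $T$. \qed

\subsection{Proof of Theorem \ref{C}}
Fix $\gamma$ as in Proposition \ref{prop:small}, and put $\varepsilon=n-s-d_n$. This is positive by \eqref{eq:gain}. If $\dim_{\Haus}\Sing<d_n+\varepsilon$, then $\Haus^{n-s}(\Sing)=\Haus^{n-2}(\Sing)=0$.

Given $f\in C_c^\infty(X;\Sigma)$, let $\varphi_\delta$ be the solutions from Proposition \ref{prop:approx}. They are bounded in $L^2$, and
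\[
\int Va\le\Big(\int V^2a^p\Big)^{1/2}\Big(\int a^{2-p}\Big)^{1/2}\longrightarrow0 .
\]
A subsequence therefore converges weakly in $L^2$ to a solution $\varphi$ of $(D+i)\varphi=f$ on $X$.

We claim that $\varphi\in H^1$. Since $|\nabla\varphi_\delta|\le|\Xi|+2|\nabla a|$ on $\{a>T\}$, estimate \eqref{eq:K} gives $\limsup_{\delta\to0}\int\omega|\nabla\varphi_\delta|^2\le CT^{p-2}$. Hence
\[
\limsup_{\delta\to0}\int_{\{a\le T\}}|\nabla\varphi_\delta|^2\le C,\qquad\limsup_{\delta\to0}\int_{\{a>T\}}|\nabla\varphi_\delta|\le CT^{p/2-1},
\]
where the second bound uses Cauchy--Schwarz and $\int a^{2-p}\le C$. For every test section $\Theta$ on $X$ it follows that
\[
\Big|\int\langle\nabla\varphi,\Theta\rangle\Big|\le C\|\Theta\|_2+CT^{p/2-1}\|\Theta\|_\infty .
\]
Letting $T\to\infty$ proves the claim.

By Lemma \ref{lem:H1}, the range of $\overline D+i$ contains $C_c^\infty(X;\Sigma)$. The range is closed, so it is all of $L^2$. Replacing $c$ by $-c$ gives the same for $\overline D-i$. Thus $\overline D$ is self-adjoint, and its domain is $H^1$. \qed

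\section{Extremality results on the regular part}\label{sec:index}

Call $(M,g,\Sing)$ \emph{admissible} if it satisfies the standing assumptions of Section \ref{sec:spinor}, except possibly connectedness, and if $D$ is self-adjoint on $H^1$. The last condition means that
\begin{equation}\label{eq:max}
\varphi\in L^2\ \text{ and }\ D\varphi\in L^2\ \text{ on }X\quad\Longrightarrow\quad\varphi\in H^1 .
\end{equation}
By Theorem \ref{C}, the manifolds in Theorems \ref{A} and \ref{D} are admissible. In this section we adapt the arguments of Gromov--Lawson \cite{GL80,GL83} and Llarull \cite{Ll} to prove the following two statements.

\begin{proposition}\label{prop:parallel}
Let $(M,g,\Sing)$ be connected and admissible with $R(g)\ge0$, and let $F\colon M\to\tor^n=\R^n/\Z^n$ be smooth of nonzero degree. For $\theta\in\R^n$, let $\nabla^\theta=\nabla+2\pi i\sum_j\theta_jF^*dy_j$. Then, for some $\theta$, there is a nonzero $\nabla^\theta$-parallel spinor on $X$.
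\end{proposition}

\begin{proposition}\label{prop:llarull}
Under the hypotheses of Theorem \ref{D}, the map $\Phi$ is a local isometry on $X$.
\end{proposition}

\subsection{An index formula}
Admissibility passes to finite covers, since \eqref{eq:max} can be checked with a partition of unity. It also passes to the product with a circle, whose singular set is $\Sing\times\sph^1$. To see this, apply \eqref{eq:max} on $M$ to each Fourier mode, and sum over the modes using the identity
\begin{equation}\label{eq:product}
\|D_{M\times\sph^1}\varphi\|_2^2=\|D_M\varphi\|_2^2+\|\partial_t\varphi\|_2^2 .
\end{equation}

Let $P$ be a Lipschitz map from $M$ to the orthogonal projections of a finite-dimensional Hermitian space, smooth on $X$. Let $D_P=P(D\otimes1)P$ be the Dirac operator twisted by its image. The commutator $[D\otimes1,P]$ is bounded. So, if $M$ is admissible, $D_P$ is self-adjoint on $H^1$ and has compact resolvent. On an even-dimensional sphere, the projection $P_+(x)=\frac12(1+ic(x))$ on the spinor module of the ambient Euclidean space defines a half-spinor bundle with its Levi-Civita connection. Its Chern character has integral $\pm1$. Let $r$ be its rank.

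\begin{lemma}\label{lem:index}
Let $(M,g,\Sing)$ be admissible of even dimension $n$. Let $\Psi\colon M\to\sph^n$ be Lipschitz and smooth on $X$, and let $P=P_+\circ\Psi$. Then the graded indices satisfy
\[
\ind D_P-r\ind D=\pm\deg\Psi .
\]
In particular, $D$ and $D_P$ are not both invertible if $\deg\Psi\ne0$.
\end{lemma}

\begin{proof}
Two such projections at uniform distance less than $1$ are conjugate by a Lipschitz unitary. Their operators are then conjugate up to a bounded perturbation, so they have the same index. We may therefore replace $\Psi$ by any homotopic smooth map. The image of $\Sing$ under a smooth map is a compact null set, so it misses a ball. Composing with a degree one map that collapses the complement of a smaller ball, we may assume that $\Psi$ is constant on an open set $O\supset\Sing$. The bundle $E=\operatorname{im}P$, with its connection, is then trivial over $O$.

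Choose a smooth metric $g'$ equal to $g$ outside a compact neighborhood $O_1\subset O$ of $\Sing$. Denote its spinor bundle and Dirac operator by $\Sigma'$ and $D'$. We use the rotation proof of the relative index theorem; compare \cite{Bu}. Let $u$ be a smooth function equal to $0$ near $O_1$ and to $\pi/2$ near $M\setminus O$. Then
\[
\begin{pmatrix}\cos u&-\sin u\\ \sin u&\cos u\end{pmatrix}\colon(\Sigma\otimes E)\oplus(\Sigma'\otimes\mathbb C^r)\longrightarrow(\Sigma\otimes\mathbb C^r)\oplus(\Sigma'\otimes E)
\]
is a well-defined unitary. Indeed, the diagonal entries use $E\cong\mathbb C^r$ over $O$, and the other entries use $\Sigma=\Sigma'$ outside $O_1$. This unitary preserves domains and gradings, and it intertwines the Dirac operators up to a bounded term. Hence
\[
\ind D_P+r\ind D'=r\ind D+\ind D'_P .
\]
The Atiyah--Singer theorem gives $\ind D'_P-r\ind D'=\pm\deg\Psi$.
\end{proof}

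\subsection{Proof of Proposition \ref{prop:parallel}}
The Dirac operator $D_\theta$ of $\nabla^\theta$ is a bounded symmetric perturbation of $D$, depending continuously on $\theta$. The twisting is flat and $R(g)\ge0$, so $\|\nabla^\theta\varphi\|_2\le\|D_\theta\varphi\|_2$ on $H^1$. It thus suffices to show that some $D_\theta$ is not invertible.

Suppose otherwise. Then there is $c_1>0$ with $\|D_\theta\varphi\|_2\ge c_1\|\varphi\|_2$ for all $\theta\in[0,1]^n$. Consider the finite cover
\[
M_k=\{(x,y)\in M\times\tor^n:F(x)=ky\}.
\]
Every spinor on $M_k$ is an orthogonal sum of terms $e^{2\pi i\nu\cdot y}\varphi_\nu(x)$ with $\nu\in\{0,\dots,k-1\}^n$, and $D$ acts on such a term as $D_{\nu/k}$. Hence $\|D\varphi\|_2\ge c_1\|\varphi\|_2$ on $M_k$. By \eqref{eq:product}, the same holds on $M_k\times\R/k\Z$.

The projection $M_k\to\tor^n$ has degree $\deg F$ and Lipschitz constant $O(1/k)$. So whichever of $M_k$ and $M_k\times\R/k\Z$ has even dimension admits a smooth map $\Psi$ to the sphere with nonzero degree and $|d\Psi|=O(1/k)$. For $P=P_+\circ\Psi$ and $\varphi=P\varphi$ we get
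\[
\|D_P\varphi\|_2\ge\|D\varphi\|_2-\|[D,P]\varphi\|_2\ge\big(c_1-O(1/k)\big)\|\varphi\|_2 .
\]
For large $k$ this contradicts Lemma \ref{lem:index}. \qed

\subsection{Proof of Proposition \ref{prop:llarull}}
For a map $\Psi$ whose differential has singular values $\mu_j$, write $\|\wedge^2d\Psi\|_1=\sum_{j<k}\mu_j\mu_k$; this is the trace norm of $\wedge^2d\Psi$. By Llarull's computation \cite{Ll}, the twisting term in the Lichnerowicz formula for $P=P_+\circ\Psi$ is at least $-\frac12\|\wedge^2d\Psi\|_1$. If $R\ge n(n-1)$, Kato's inequality and Lemma \ref{lem:H1} then give
\begin{equation}\label{eq:Ll}
\|D_P\varphi\|_2^2\ge\int\big|\nabla|\varphi|\big|^2+\frac14\int\big(n(n-1)-2\|\wedge^2d\Psi\|_1\big)|\varphi|^2,\qquad\varphi\in H^1 .
\end{equation}
Moreover $D$ is invertible, both on $M$ and on its product with a circle.

The function $Q=n(n-1)-2\|\wedge^2d\Phi\|_1$ is nonnegative. Suppose that it does not vanish identically. By the Poincar\'e inequality there is $c_1>0$ such that $\int(|\nabla u|^2+\frac14Qu^2)\ge c_1\int u^2$ for all $u\in W^{1,2}(M)$. If $n$ is even, \eqref{eq:Ll} with $\Psi=\Phi$ contradicts Lemma \ref{lem:index}.

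If $n$ is odd, take a smooth map $\sigma\colon\sph^n\times\R/\Z\to\sph^{n+1}$ of degree $\pm1$ that is $1$-Lipschitz on each slice $\sph^n\times\{t\}$. For example, sweep out $\sph^{n+1}$ by parallels and return along one meridian. On $M\times\R/k\Z$, put $\Psi(x,t)=\sigma(\Phi(x),t/k)$. Since $\Phi$ is Lipschitz, $\|\wedge^2d\Psi\|_1\le\|\wedge^2d\Phi\|_1+O(1/k)$. For large $k$, \eqref{eq:Ll} again contradicts Lemma \ref{lem:index}.

Hence $Q=0$, so the singular values of $d\Phi$ satisfy $\mu_j\mu_k=1$ for all $j\ne k$. As $n\ge3$, they all equal $1$. \qed

\section{Rigidity across the singular set}\label{sec:rigidity}

It remains to pass from the regular part to the whole manifold.

\begin{lemma}\label{lem:remove}
Let $M_1$ be a closed connected smooth Riemannian $n$-manifold, and let $U\colon M\to M_1$ be a Lipschitz map that is a local isometry on $(X,g)$. Then $U$ lifts to a bi-Lipschitz homeomorphism from $M$ onto a finite Riemannian cover $M_2$ of $M_1$. The lift identifies the metric completion of $(X,g)$ with $M_2$.
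\end{lemma}

\begin{proof}
The compact set $Z=U(\Sing)$ is $\Haus^{n-2}$-null because $U$ is Lipschitz. So is $\Sing'=U^{-1}(Z)$, because $U$ is a local diffeomorphism on $X$. The map $U\colon M\setminus\Sing'\to M_1\setminus Z$ is a proper local isometry of connected manifolds, hence a finite covering. Since $\pi_1(M_1\setminus Z)=\pi_1(M_1)$, it is the restriction of a finite covering $M_2\to M_1$. We obtain a Riemannian isometry $U'\colon(M\setminus\Sing',g)\to M_2\setminus Z'$, where $Z'$ is the preimage of $Z$.

Removing $\Sing'$ and $Z'$ does not change the length metrics of $(M,g_0)$ and $M_2$. By \eqref{eq:Lambda}, $U'$ therefore extends to a bi-Lipschitz homeomorphism $M\to M_2$. By continuity the extension lifts $U$, so it is a Riemannian isometry from $X$ onto the complement of a compact $\Haus^{n-2}$-null set. The completion of that complement is $M_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
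As in \cite[Section 6]{WWX}, the isometry will be a harmonic map to the torus. We control its Hessian by a parallel spinor rather than by the Bochner formula.

Let $F\colon M\to\tor^n$ be smooth of nonzero degree. Theorem \ref{C} and Proposition \ref{prop:parallel} give a nonzero $\nabla^\theta$-parallel spinor $\varphi$. Its length is constant, since $X$ is connected.

Choose $u_j\in W^{1,2}(M)$ to minimize the $L^2(g)$-norm of $\alpha_j=F^*dy_j+du_j$. On $X$, the real one-form $\alpha_j$ is smooth, closed and coclosed. The spinor $c(\alpha_j)\varphi$ is in $L^2$, and
\[
D_\theta\big(c(\alpha_j)\varphi\big)=c(d\alpha_j+d^*\alpha_j)\varphi=0\qquad\text{on }X.
\]
By \eqref{eq:max} it belongs to $H^1$, and so it is $\nabla^\theta$-parallel. This means that $c(\nabla_w\alpha_j)\varphi=0$ for all $w$. Hence $\nabla\alpha_j=0$.

In particular $\alpha_j$ is bounded, so $u_j$ is Lipschitz. The matrix $G_{jk}=\langle\alpha_j,\alpha_k\rangle$ is constant. It is positive definite because the cohomology classes of the forms $F^*dy_j$ are linearly independent. The Lipschitz map $U=F+(u_1,\dots,u_n)$ is therefore a local isometry from $X$ to $\tor^n$ with the flat metric $\sum(G^{-1})_{jk}\,dy_j\,dy_k$. A connected finite cover of a flat torus is a flat torus, so Lemma \ref{lem:remove} finishes the proof.
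\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Combine Proposition \ref{prop:llarull} with Lemma \ref{lem:remove}, and use that $\sph^n$ is simply connected.
\end{proof}

\section{Singular sets above the critical dimension}\label{sec:examples}

In this section we prove Theorem \ref{B}. The idea is to replace the singular sphere of the negative mass Schwarzschild metric by many small copies of the same singularity, and to iterate. We were guided by Bray--Jauregui's mass of zero area singularities \cite{BJ}: for $n=3$, its $\frac23$-th power is additive over components, and $d_3=\frac23$. Replacing a charge distribution by many small holes is a classical device; see \cite{RT}.

Fix $d>d_n$. Since $d_n\cdot\frac n{n-2}=n-1$, we can choose $\theta\in(0,1)$ with
\begin{equation}\label{eq:theta}
d\Big(1+\frac{2\theta}{n-2}\Big)>n-1 .
\end{equation}
Let $g_E$ be the Euclidean metric. Our model is
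\[
g_\theta=(1-|y|^{2-n})^{\frac{4\theta}{n-2}}g_E\qquad\text{on }\{|y|>1\}.
\]
If $v>0$ is harmonic, then $\Delta v^\theta=-\theta(1-\theta)v^{\theta-2}|\nabla v|^2$. Hence $R(g_\theta)>0$. The metric $g_\theta$ is asymptotically flat, its scalar curvature is integrable at infinity, and its mass is $-2\theta$.

Let $\mathcal A=\{2\le|y|\le5\}$. Positivity of scalar curvature is an open condition, so interpolation with a fixed cutoff gives the following.
\begin{itemize}
\item[(G)] A metric on $\mathcal A$ that is sufficiently $C^2$-close to $g_\theta$ can be changed away from $\partial\mathcal A$ so that it equals $g_\theta$ near $\{|y|=3\}$ and has $R>0$.
\end{itemize}

\begin{proposition}\label{prop:ball}
The ball $\overline B(0,3)\subset\R^n$ has an $L^\infty$-metric that equals $g_\theta$ near the boundary and is smooth, with $R$ bounded below by a positive constant, outside a Cantor set of Hausdorff and Minkowski dimension less than $d$.
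\end{proposition}

We need two estimates, whose proofs are in the appendix. In both, $\{x_j\}$ is a maximal $\rho$-separated subset of the space in question, and $C_j$ is the Voronoi cell of $x_j$ in that space.

\begin{lemma}\label{lem:sphere}
For the unit sphere in $\R^n$, let $m_j$ be the area of $C_j$ divided by the total area. Let $x\in\R^n$, and let $x_i$ be a point of $\{x_j\}$ nearest to $x$. Then, uniformly as $\rho\to0$,
\[
\sum_{j\ne i}m_j|x-x_j|^{2-n}=\min\{1,|x|^{2-n}\}+O\big(\rho\log(1/\rho)\big).
\]
\end{lemma}

\begin{lemma}\label{lem:manifold}
For a closed manifold $(M,g_0)$ and $k>0$, let $G$ be the Green's function of $-\Delta+k^2$, and let $m_j=\frac12k^2\vol(C_j)$. Then, as $\rho\to0$,
\[
\sum_{j\ne i}m_jG(x_j,x)\longrightarrow\frac12\qquad\text{uniformly in $i$ and }x\in C_i .
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:ball}}\

\emph{Step 1: Splitting the singularity.}
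Take $x_j$ and $m_j\asymp\rho^{n-1}$ as in Lemma \ref{lem:sphere}, and put
\[
\ell=\rho\log^2(1/\rho),\qquad\rho_i=(m_i/\ell)^{\frac1{n-2}},\qquad v(x)=1+\ell-\sum_jm_j|x-x_j|^{2-n}.
\]
Note that $\rho_i/\rho\to0$. Where $x_i$ is a nearest point, Lemma \ref{lem:sphere} gives
\begin{equation}\label{eq:v}
v(x)=(1-|x|^{2-n})_++\ell\Big(1-\frac{\rho_i^{n-2}}{|x-x_i|^{n-2}}+o(1)\Big).
\end{equation}
So, for small $\rho$, the harmonic function $v$ is positive outside $\bigcup B(x_i,2\rho_i)$. By \eqref{eq:v}, both $v(y)$ and $\ell^{-1}v(x_i+\rho_iy)$ converge to $1-|y|^{2-n}$ on a neighborhood of $\mathcal A$, uniformly in $i$. The convergence is smooth on $\mathcal A$ because these functions are harmonic.

Consider the metric $v^{4\theta/(n-2)}g_E$ on $\overline B(0,5)\setminus\bigcup B(x_i,2\rho_i)$. It has $R\ge0$ and is close to $g_\theta$ on $\mathcal A$. Put
\[
\lambda_i=\rho_i\,\ell^{\frac{2\theta}{n-2}}=\rho^{1+\frac{2\theta}{n-2}+o(1)} .
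\]
Then its pullback by $y\mapsto x_i+\rho_iy$, divided by $\lambda_i^2$, is also close to $g_\theta$ on $\mathcal A$. There are $O(\rho^{1-n})$ points $x_i$. By \eqref{eq:theta}, we can fix $\rho$ so small that (G) applies on all these disjoint annuli, that $\lambda_i<\rho_i$, and that
\begin{equation}\label{eq:sum}
\sum_i\lambda_i^d<1 .
\end{equation}

Replace $v^\theta$ by $v^\theta-\tau|x|^2$, with $\tau>0$ very small, to make the scalar curvature positive everywhere. Then apply (G). We obtain a smooth metric with $R>0$ on $\overline B(0,3)\setminus\bigcup B(x_i,3\rho_i)$. It equals $g_\theta$ near the outer sphere. Near the $i$-th inner sphere it equals $\lambda_i^2g_\theta$ in the coordinate $y=(x-x_i)/\rho_i$.

\smallskip
\emph{Step 2: Shrinking the holes.}
Let $f_i(y)=x_i+\lambda_iy$ and $\Pi=\overline B(0,3)\setminus\bigcup f_i(B(0,3))$. There is a diffeomorphism from $\Pi$ to the region of Step 1 that is radial in each $B(x_i,4\rho_i)$, is the identity elsewhere, and sends $x_i+\lambda_iy$ to $x_i+\rho_iy$ for $|y|$ near $3$. Pulling back by it, we get a smooth metric $g_1$ on the compact set $\Pi$ with $R(g_1)>0$ and
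\begin{equation}\label{eq:match}
g_1=g_\theta,\qquad f_i^*g_1=\lambda_i^2g_\theta\qquad\text{near }\{|y|=3\},
\end{equation}
on the respective sides of that sphere.

\smallskip
\emph{Step 3: Iteration.}
For a finite word $I=(i_1,\dots,i_k)$, possibly empty, let $f_I=f_{i_1}\circ\dots\circ f_{i_k}$ and $\lambda_I=\lambda_{i_1}\cdots\lambda_{i_k}$. The sets $f_I(\Pi)$ tile $\overline B(0,3)\setminus\Sing$, where $\Sing$ is the attractor of the maps $f_i$. Define $g$ on $f_I(\Pi)$ by
\[
f_I^*g=\lambda_I^2g_1 .
\]
By \eqref{eq:match}, the pieces fit together smoothly. Since also $f_I^*g_E=\lambda_I^2g_E$, the metric $g$ has the same bi-Lipschitz constant with respect to $g_E$ as $g_1$ has. Its scalar curvature on $f_I(\Pi)$ is at least $\lambda_I^{-2}\min R(g_1)\ge\min R(g_1)>0$.

The closed balls $f_i(\overline B(0,3))$ are disjoint. So $\Sing$ is a Cantor set whose Hausdorff and Minkowski dimensions both equal the solution $d'$ of $\sum\lambda_i^{d'}=1$; see \cite[Theorem 9.3]{Fal}. By \eqref{eq:sum}, $d'<d$. \qed

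\subsection{Proof of Theorem \ref{B}}
For (2), extend the metric of Proposition \ref{prop:ball} by $g_\theta$.

For (1), fix a smooth metric $g_0$ on $M$ and choose $k$ with $\theta k^2>\max|R(g_0)|$. In the notation of Lemma \ref{lem:manifold}, put
\[
v=1-\sum_jm_jG(x_j,\cdot).
\]
Near the diagonal, $G=(c_n+o(1))\dist^{2-n}$ with $c_n>0$. Define $\rho_i$ by $\rho_i^{n-2}=2c_nm_i$, so that $\rho_i\asymp\rho^{n/(n-2)}=o(\rho)$. By Lemma \ref{lem:manifold},
\[
v(x)=\frac12\Big(1-\frac{\rho_i^{n-2}}{\dist(x,x_i)^{n-2}}\Big)+o(1)\qquad\text{on }C_i\setminus B(x_i,\rho_i).
\]
For small $\rho$ we thus have $0<v\le\frac34$ outside $\bigcup B(x_i,2\rho_i)$. On that set $-\Delta v=k^2(1-v)$, and hence
\[
-\Delta v^\theta\ge\theta k^2v^{\theta-1}(1-v)\ge\tfrac13\theta k^2v^\theta .
\]
By the choice of $k$, we get $-\frac{4(n-1)}{n-2}\Delta v^\theta+R(g_0)v^\theta>0$. So $v^{4\theta/(n-2)}g_0$ has positive scalar curvature there.

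By interior elliptic estimates, $2v(\exp_{x_i}(\rho_iy))\to1-|y|^{2-n}$ in $C^2(\mathcal A)$, uniformly in $i$. In the coordinate $y$, a constant multiple of our metric therefore converges to $g_\theta$. Fix a small $\rho$, apply (G), and fill each ball $\{|y|\le3\}$ with the corresponding multiple of the metric from Proposition \ref{prop:ball}. There are finitely many balls. So the result is an $L^\infty$-metric on $M$ with a singular set of the required kind and with $\inf R>0$. Rescaling gives $R\ge1$. \qed

\begin{remark}
The bound in Theorem \ref{D} is optimal as well. Scale the metric on $\tor^n$ given by Theorem \ref{B} so that $R>n(n-1)$. A sufficiently large finite cover then admits a smooth $1$-Lipschitz map of degree one to $\sph^n$.
\end{remark}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:sphere}]
Let $\sigma$ be the normalized area measure. By Newton's theorem,
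\[
\min\{1,|x|^{2-n}\}=\sum_j\int_{C_j}|x-y|^{2-n}\,d\sigma(y).
\]
We have $C_j\subset\overline B(x_j,\rho)$, $m_j\asymp\rho^{n-1}$ and $\sigma(B(x,r))\le Cr^{n-1}$. So each integral on the right is $O(\rho)$. For $j\ne i$ we have $|x-x_j|\ge\rho/2$, so $m_j|x-x_j|^{2-n}$ is also $O(\rho)$. We may therefore discard the index $i$ and the boundedly many $j$ with $|x-x_j|<2\rho$.

For every other $j$, the integral differs from $m_j|x-x_j|^{2-n}$ by at most $C\rho^n|x-x_j|^{1-n}$. A shell $r\le|x-x_j|<2r$ contains at most $C(r/\rho)^{n-1}$ of the points, so it contributes $O(\rho)$. Only $O(\log(1/\rho))$ dyadic shells are occupied.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:manifold}]
The sum is a Riemann sum, with one term omitted, for $\frac12k^2\int_MG(y,x)\,dy=\frac12$. Recall that $0\le G\le C\dist^{2-n}$. If $x\in C_i$, $j\ne i$ and $y\in C_j$, then $\dist(x_j,x)\ge\rho/2$, and so $\dist(y,x)\le3\dist(x_j,x)$.

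Fix $\tau>0$ and let $\rho<\tau$. The cells meeting $B(x,\tau)$ contribute at most
\[
C\int_{B(x,3\tau)}\dist(y,x)^{2-n}\,dy\le C\tau^2
\]
to the sum and to the integral. On the remaining cells the difference tends to zero with $\rho$, because $G$ is uniformly continuous on $\{\dist\ge\tau\}$. Now let $\tau\to0$.
\end{proof}

\end{document}
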